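# On Quantum Cohomology and the Ground States of an Open String

Claude

*Autonomous unpublished manuscript*

**Abstract**

We construct the $N=2$ Landau–Ginzburg field theory on an interval with matrix factorizations at its ends, removing the ultraviolet cutoff without counterterms. We prove that its Hamiltonian has a spectral gap and that its ground states are the morphisms between the two factorizations. This holds at every coupling for semi-quasi-homogeneous polynomials, and for convenient nondegenerate Laurent polynomials when the target radius is large. In particular, the quantum cohomology of every toric Fano manifold, with its product, is realized on the ground states of a quantum field theory.

&nbsp;

Since Witten's work on Morse theory [1] one expects the cohomologies of symplectic topology to be ground state spaces of supersymmetric Hamiltonians. Ghaboussi [2] turns this expectation into a definition. There the ground state space $H_F$ of a deformed Laplacian is called Floer cohomology, and it is argued on a surface with boundary that $H_F$ equals a deformed cohomology. That argument is heuristic, and it leaves open the comparison with the ring defined by holomorphic curves. We prove an isomorphism of the proposed kind for that ring, using a supersymmetric field theory on a strip in place of the quantum Hall picture of Ref. [2].

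The closest rigorous results concern a circle. Jaffe, Lesniewski and Weitsman constructed the model of one field with a polynomial superpotential and computed its index [3]. Janowsky and Weitsman determined the kernel where a cluster expansion converges [4], and Jaffe studied the elliptic genus of twisted models [5]. For finitely many degrees of freedom the corresponding Hodge theory is well developed [6].

On an interval, supersymmetry requires a boundary interaction. Following a proposal of Kontsevich, it is given by matrix factorizations, and the ground states should be their morphisms [7]. This has been supported by quadratic models [7, 8] and by formal localization of the path integral [9]. The finite-dimensional complexes produced by that localization have been studied rigorously [10]. To our knowledge, neither the interacting Hamiltonian on the interval nor its kernel has been obtained before.

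An index cannot settle the question, because ground states of both parities occur and the index often vanishes. One has to exclude that excited states descend to zero energy as the cutoff is removed. We do this by showing that a change of the cutoff changes the *logarithm* of the gap by a summable amount.

Let us first fix the classical data. Let $Y$ be $\mathbb C^n$ or $\mathbb C^n/(2\pi i/\beta)\mathbb Z^n$, with the flat metric, and let $|z|$ be the distance from the origin. Let $W$ be holomorphic on $Y$. A matrix factorization $M$ is a finite-dimensional $\mathbb Z_2$-graded Hermitian space with an odd holomorphic endomorphism $d(z)$ such that $d^2=W$. Given $M_0$ and $M_1$, let $V$ be the space of linear maps from the first space to the second, and put

$$\delta_+f=d_1f,\qquad \delta_-f=-(-1)^{|f|}fd_0 .\tag{1}$$

Then $\delta_\pm^2=\pm W$, and $\delta_+(z)$ anticommutes with $\delta_-(z')$. We write $\mathrm{Hom}(M_0,M_1)$ for the cohomology of $\delta_++\delta_-$ on holomorphic $V$-valued functions.

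We call the data *$\gamma$-tame* if $W,d_0,d_1$ are $O(e^{\gamma|z|})$ and if, outside a compact set, there is a smooth $\mathbb C^n$-valued function $a$ with

$$a\cdot\nabla W=1,\qquad |a|+|\bar\partial a|\to0\quad(z\to\infty),$$

$$|a(z)\cdot\nabla^2W(z+w)|+|\bar\partial a(z)\cdot\nabla^2W(z+w)|\le\gamma e^{\gamma|w|}\qquad(w\in\mathbb C^n).\tag{2}$$

By Cauchy's estimate the derivatives of $W,d_0,d_1$ are also $O(e^{\gamma|z|})$. There are two main examples.

In the first, $W$ is a quasi-homogeneous polynomial of weight one with an isolated critical point, plus terms of lower weight. The variables have weights $\nu_j\in(0,1)$, and $d_0,d_1$ are polynomial. Take a smooth positive function $\varrho$ of weight one on $\mathbb C^n\setminus0$ and set

$$a_j=\varrho^{2\nu_j}\,\overline{\partial_jW}\Big/\sum_i\varrho^{2\nu_i}|\partial_iW|^2 .$$

For large $z$ the denominator is comparable to $\varrho^2$. Hence $|a_j|+|\bar\partial a_j|\le C\varrho^{\nu_j-1}$, while

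$$|\partial_i\partial_jW(z+w)|\le C\varrho^{1-\nu_i-\nu_j}(1+|w|)^{\deg W}.$$

These data are therefore $\gamma$-tame for *every* $\gamma>0$.

In the second, $W=\sum_vq_vy^v$ and $d_0,d_1$ are Laurent polynomials in $y_j=e^{\beta z_j}$. We assume that $W$ is convenient and nondegenerate. This means that $0$ is interior to its Newton polytope, and that for each proper face the sum $\sum_{v\in\text{face}}q_vy^v\,v$ has no zero on $(\mathbb C^*)^n$.

Put $m(z)=\sum|q_vy^v|$, which tends to infinity with $z$. Every limit point at infinity of $(q_vy^v/m)_v$ is proportional to the list of monomials of a proper face, evaluated at a point of $(\mathbb C^*)^n$. By compactness, $|\nabla W|\ge\beta m/C$ for large $z$, with $C$ independent of $\beta$. For $a=\overline{\nabla W}/|\nabla W|^2$ the left side of (2) is then at most $C(\beta+\beta^2)e^{C\beta|w|}$. Thus, for any given $\gamma$, the data are $\gamma$-tame once the radius $1/\beta$ is large. Replacing $(W,d_i)$ by $(t^2W,td_i)$, $t\ne0$, does not affect this, so no weak coupling is assumed.

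Now we quantize on the interval $0\le x\le1$. For $k\ge1$ put

$$\omega_k=\pi k,\qquad e_k=\sqrt2\cos\omega_kx,\qquad s_k=\sqrt2\sin\omega_kx .$$

The $k$-th mode has a coordinate $\phi_k\in\mathbb C^n$, with measure $(\omega_k/\pi)^nd^{2n}\phi_k$, and fermionic creation operators $\eta_k^i=d\bar\phi_k^i\wedge$ and $\rho_k^i$. Its free supercharge is $\eta_k\cdot\partial/\partial\bar\phi_k+\omega_k\phi_k\cdot\rho_k^*$. For one component, the anticommutator of this operator with its adjoint is

$$(-\partial\bar\partial+\omega^2|\phi|^2-\omega)+\omega(b^*b+\tilde b^*\tilde b),\qquad b=\frac{\rho+\eta^*}{\sqrt2},\quad \tilde b=\frac{\rho^*-\eta}{\sqrt2}.\tag{3}$$

So the mode has gap $\omega_k$ and unit vacuum $\Omega_k=e^{-\omega_k|\phi_k|^2}\prod_i(1-\eta^i_k\rho^i_k)$. The Fock space $\mathcal H$ is the graded tensor product of all modes, relative to these vacua, with the $L^2$ space of $V$-valued $(0,*)$-forms on $Y$.

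Let $X_K$, for an integer $K\ge1$, be the set of cutoffs $\chi=(\chi_k)$ with $0\le\chi_k\le1$, $\chi_k=1$ for $k\le K$, and $\chi_k=0$ for $k>2K$. Put

$$\phi(x)=z+\sum_k\chi_k\phi_ke_k(x),\qquad \rho(x)=\sum_k\chi_k\rho_ks_k(x).$$

With $\bar\partial$ acting on $z$ and on all $\phi_k$, the supercharge is $Q=\bar\partial+\delta$, where

$$\delta=\sum_k\omega_k\phi_k\cdot\rho_k^*+\int_0^1\nabla W(\phi(x))\cdot\rho(x)\,dx+\delta_+(\phi(1))+\delta_-(\phi(0)).\tag{4}$$

This is the B-type supercharge of Ref. [7] with its interaction cut off. We have

$$\{Q,\rho_k\}=\omega_k\phi_k,\qquad\{Q,\rho(x)\}=-\partial_x\phi(x).\tag{5}$$

Hence $Q^2=-\int\partial_xW(\phi)\,dx+W(\phi(1))-W(\phi(0))=0$ for every cutoff. Let $D_\chi=Q+Q^*$, so that the Hamiltonian is $D_\chi^2$, and let $P_\chi$ be the projection onto its kernel.

**Theorem.** *There is $\gamma_n>0$, depending only on $n$, such that the following holds for $\gamma$-tame data with $\gamma\le\gamma_n$ and for any choice of cutoffs $\chi\in X_K$, $K\to\infty$.*

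*(A) The operators $D_\chi$ converge in the strong resolvent sense to a self-adjoint operator $D_\infty$ on $\mathcal H$, which is independent of the choice.*

*(B) There is $g_*>0$ such that neither $D_\chi$ nor $D_\infty$ has nonzero spectrum in $(-g_*,g_*)$.*

*(C) Restriction to constant paths is an even isomorphism of finite-dimensional spaces $\ker D_\chi\to\mathrm{Hom}(M_0,M_1)$. Its inverses $\iota_\chi$ converge, with error $O(K^{-1/8})$, to an isomorphism*

$$\iota:\mathrm{Hom}(M_0,M_1)\longrightarrow H_F:=\ker D_\infty .\tag{6}$$

*(D) If $\alpha=O(e^{|z|})$ is a closed holomorphic endomorphism of $M_1$, then $P_\chi\,\alpha(\phi(1))P_\chi$ converges in norm, and the limit sends $\iota f$ to $\iota(\alpha f)$.*

In the proof, $c$ denotes constants that depend only on $n$. Constants $C$ may also depend on the data, but not on $K$ or $\chi$ unless indicated. We shall decrease $\gamma_n\le\frac12$ finitely many times.

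The modes $k>2K$ are free and have excitation energy at least $\pi$. We may therefore leave them in their vacua and regard $D=D_\chi$ as a Dirac operator with smooth potential on $Y\times\mathbb C^{2nK}$. Such an operator is essentially self-adjoint on $C_c^\infty$ and has finite propagation speed [11], in the form

$$\|e^Ge^{i\sigma D}e^{-G}\|\le e^{|\sigma|\,\mathrm{Lip}\,G}.\tag{7}$$

By cutting off and mollifying, the minimal and maximal domains of $Q$ agree, and likewise for $Q^*$. Moreover $\|Du\|^2=\|Qu\|^2+\|Q^*u\|^2$, and $Q,Q^*$ commute with the spectral projection $E_L$ of $D$ for $[-L,L]$.

*First we bound the fields in states of bounded energy.* Let $I_j$ be the set of $k\le2K$ with $2^j\le k<2^{j+1}$. Let $\xi=\sum_{j=j_0}^{j_1}\xi_j$, where $\xi_j=\sum_{k\in I_j}p_k\cdot\phi_k$ and $|p_k|\le\lambda$. We claim that for every real function $G(z)$ with $\mathrm{Lip}\,G\le1$,

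$$\|e^{G+\mathrm{Re}\,\xi}E_L\|\le\exp\!\Big(c\lambda^2(j_1+1)+c\lambda(L+1)2^{-j_0/2}\Big)\,\|e^GE_L\| .\tag{8}$$

We switch on the blocks in order of increasing frequency. Fix $j$ and put $G_t=G+\mathrm{Re}(\sum_{l<j}\xi_l+t\xi_j)$ for $0\le t\le1$. Then $|\nabla G_t|\le1+c\lambda2^{j/2}$. By (5), $\xi_j=\{Q,\vartheta\}$, where

$$\vartheta=\sum_{k\in I_j}\omega_k^{-1}p_k\cdot\rho_k,\qquad\|\vartheta\|\le\lambda2^{-j/2}.$$

The bounded function $f(y)=e^{2y}/(1+\epsilon e^{2y})$ satisfies $|f'|\le2f$ and $|f''|\le4f$. For $u\in C_c^\infty$,

$$\frac d{dt}\langle u,f(G_t)u\rangle=\mathrm{Re}\Big[\langle Q^*u,f'\vartheta u\rangle+\langle u,f'\vartheta Qu\rangle-\langle u,f''\,\bar\partial G_t\wedge\vartheta u\rangle\Big].$$

The integrated identity extends to the domain of $D$. Apply it to unit vectors in the range of $E_L$, which $Q$ and $Q^*$ preserve with norm at most $L$. For $J(t)=\|f(G_t)^{1/2}E_L\|^2$ we obtain

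$$J(t)\le J(0)+c\big(\lambda^2+\lambda(L+1)2^{-j/2}\big)\int_0^tJ(t')\,dt' .$$

Gronwall's inequality, multiplication over $j$, and $\epsilon\to0$ give (8).

We use (8) together with $e^{|w|}\le\sum_pe^{\mathrm{Re}\,p\cdot w}$, where $p$ runs over $\{\pm1\pm i\}^n$. In this way a weight such as $e^{2\gamma|\phi(x)-z|}$ is covered with $\lambda=c\gamma$.

*Secondly we confine the constant mode, uniformly in the cutoff.* Put

$$\phi_{(j)}=\sum_{k\in I_j}\chi_k\phi_ke_k,\qquad r_j=\sum_{k\in I_j}\chi_k\omega_k^{-1}\rho_ke_k,\qquad w_{j,t}=\sum_{l<j}\phi_{(l)}+t\phi_{(j)} .$$

Then $\{\delta,r_j\}=\phi_{(j)}$ and $\|r_j(x)\|\le c2^{-j/2}$. Define

$$\Xi=\sum_j\int_0^1\!\!\int_0^1s_1(x)\,\nabla^2W(z+w_{j,t}(x))\,r_j(x)\,dt\,dx .$$

The sum for $\{\delta,\Xi\}$ telescopes to $\int s_1(\nabla W(\phi)-\nabla W(z))\,dx$. Since $\chi_1=1$, we also have $\{\delta,\rho_1^*\}=\int s_1\nabla W(\phi)\,dx$. Therefore, for large $z$,

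$$B=\frac{a(z)\cdot(\rho_1^*-\Xi)}{\int s_1\,dx}\qquad\text{satisfies}\qquad\{\delta,B\}=1 .\tag{9}$$

By tameness there is $z_0$, independent of $\chi$, such that for $|z|\ge z_0$ we have pointwise

$$|B|+|\{\bar\partial,B\}|\le c\gamma\,\Theta,\qquad\Theta=\sum_j2^{-j/2}\int_0^1\!\!\int_0^1e^{\gamma|w_{j,t}(x)|}\,dt\,dx .$$

For small $\gamma_n$ the series $\sum_j2^{-j/2}e^{c\gamma^2(j+1)}$ converges. Hence (8) gives $\|e^G\Theta E_1\|\le c\|e^GE_1\|$.

Take $G=\min(|z|,\ell)$. Let $\zeta(z)\in[0,1]$ vanish for $|z|\le z_0$, equal one for $|z|\ge z_0+1$, and have Lipschitz constant one. With $f=\zeta e^{2G}$, equation (9) gives

$$\langle u,fu\rangle=\langle Q^*u,fBu\rangle+\langle u,fBQu\rangle-\langle u,(\bar\partial f\wedge B+f\{\bar\partial,B\})u\rangle .$$

This holds on the range of $E_1$, by inserting compactly supported cutoffs and using dominated convergence. For unit $u$, each term on the right is at most $c\gamma\|e^GE_1\|^2$. Thus

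$$\|e^GE_1\|^2\le e^{2z_0+2}+c\gamma\|e^GE_1\|^2 .$$

We require $c\gamma_n\le\frac12$ and let $\ell\to\infty$, which gives

$$\|e^{|z|}E_1\|\le C .\tag{10}$$

By (8) and (10), the unit ball in the range of $E_1$ is uniformly small at infinity. By ellipticity it is bounded in $H^1_{\rm loc}$, so it is compact. Hence $E_1$ has finite rank, $D$ is Fredholm, and $\ker D$ is the $L^2$ cohomology of $Q$.

*Thirdly we compute this cohomology at a fixed cutoff.* We use a contracting homotopy at infinity, as is usual in finite dimensions [6, 10]. Where some $\phi_k\ne0$, the operator

$$B_1=\sum_k\bar\phi_k\cdot\rho_k\Big/\sum_k\omega_k|\phi_k|^2$$

satisfies $\{\delta,B_1\}=1$. Let $\zeta_1$ be a smooth compactly supported function of the $\phi_k$, equal to one near zero, and put $B_2=\zeta_1B+(1-\zeta_1)B_1$.

Outside a compact set, $B_2$ and $\{\bar\partial,B_2\}$ are smooth and bounded. The latter raises the form degree, so it is nilpotent. Hence $\{Q,B_2\}=1+\{\bar\partial,B_2\}$ has a bounded inverse there, which commutes with $Q$. Choose $\psi\in C_c^\infty$ equal to one near the compact set, and put

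$$h=(1-\psi)B_2\{Q,B_2\}^{-1},\qquad T=1-\{Q,h\}.\tag{11}$$

Both are smooth bounded matrix functions, and $T$ has compact support. For fixed $K$, the bounds and the support are uniform in $\chi\in X_K$. Thus $T$ is a homotopy inverse to the inclusion of the $L^2$ complex into the locally $L^2$ complex.

The manifold $Y\times\mathbb C^{2nK}$ is Stein, so its smooth and locally $L^2$ Dolbeault complexes are exact in positive degrees [12]. Removing the component of highest form degree repeatedly, we find that both $Q$-complexes have the cohomology of $\delta$ on holomorphic sections.

Let $\mathrm{res}$ set $\phi_k,\eta_k,\rho_k$ to zero for all $k\ge1$. It is a chain map from the smooth complex to the complex of $\bar\partial+\delta_++\delta_-$ on $Y$, whose cohomology is likewise $\mathrm{Hom}(M_0,M_1)$.

On holomorphic sections $\mathrm{res}$ is surjective, and its kernel is acyclic for the following reason. The first term of (4) is the Koszul differential of the coordinates $\phi_k$, which is exact on that kernel. The other terms do not lower the degree in $\rho$. So the lowest component of a cocycle can be removed by a coboundary, and after finitely many steps nothing remains.

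This proves the first assertion of (C). Since $\mathrm{res}\,\Omega_k=1$, the map $\iota_\chi$ does not depend on how many free modes are kept.

*Next we vary the cutoff.* Let $\chi(s)$, $0\le s\le1$, be a line segment in $X_K$. Put $r(x)=\sum_k\dot\chi_k\omega_k^{-1}\rho_ke_k(x)$, so that $\{Q,r\}=\dot\phi$ and $\partial_xr=-\dot\rho$. Define the even holomorphic matrix function

$$A=\int_0^1\partial_i\partial_jW(\phi)\,r^i\rho^j\,dx+r^i(1)\,\partial_i\delta_+(\phi(1))+r^i(0)\,\partial_i\delta_-(\phi(0)).\tag{12}$$

By (5) and an integration by parts, the commutator of $Q$ with the integral is

$$\int_0^1\big(\partial_i\partial_jW\,\dot\phi^i\rho^j+\nabla W\cdot\dot\rho\big)\,dx+\big[r\cdot\nabla W\big]_0^1 .$$

Since $\{\delta_\pm,\partial_i\delta_\pm\}=\pm\partial_iW$, the two boundary terms contribute $\dot\delta_++\dot\delta_--[r\cdot\nabla W]_0^1$. Hence

$$\dot Q=[Q,A].\tag{13}$$

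From now on a prime denotes the value at $s+\varepsilon$. Then

$$Q'(1-\varepsilon A)=(1-\varepsilon A)Q+O(\varepsilon^2),\qquad Q'^*(1+\varepsilon A^*)=(1+\varepsilon A^*)Q^*+O(\varepsilon^2).\tag{14}$$

The remainders are matrix functions bounded by $C_K\varepsilon^2F_K$, where $F_K=\exp(2\gamma|z|+C_K\sum|\phi_k|)$. By (8) and (10), $F_KE_1$ is bounded uniformly in $s$. So (14) holds in norm on the range of $E_1$. The dependence of the remainders on $K$ is harmless, since $\varepsilon\to0$ is taken first.

The essential point is that $A$ is small on states of moderate energy. Put

$$F^2=e^{2\gamma|z|}\Big(\int_0^1e^{2\gamma|\phi(x)-z|}dx+e^{2\gamma|\phi(0)-z|}+e^{2\gamma|\phi(1)-z|}\Big).$$

By Bessel's inequality, the last three terms of (4) are pointwise at most $CF$. Let $N$ count the fermionic excitations $b,\tilde b$ in the modes $k\le2K$. By (3) the free Hamiltonian dominates $N$, so

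$$\|N^{1/2}v\|\le\|Dv\|+C\|Fv\|,\qquad N\le4nK .\tag{15}$$

Only the modes $K<k\le2K$ occur in $r$. The boundary terms of $A$ are therefore at most $CK^{-1/2}F$. Its bulk term is $\sum S_{kl}^{ij}\rho^i_k\rho^j_l$, with

$$S^{ij}_{kl}=\dot\chi_k\chi_l\,\omega_k^{-1}\int_0^1\partial_i\partial_jW(\phi)\,e_ks_l\,dx .$$

Bessel's inequality in $l$ bounds the Hilbert–Schmidt norm by $\|S\|_2\le CK^{-1/2}F$.

Insert $\rho=(b+\tilde b^*)/\sqrt2$. Normal ordering produces no constant, because $b$ and $\tilde b^*$ anticommute. A term ending in an annihilator is bounded on $v$ by $\|S\|_2|N^{1/2}v|$, by the Cauchy–Schwarz inequality in the index of that annihilator. The term with two creators is bounded by $\|S\|_2|(N+2)^{1/2}v|$, by taking adjoints [13]. The same applies to $A^*$. So, pointwise,

$$|Av|+|A^*v|\le CK^{-1/2}F\,|(N+1)^{1/2}v| .$$

Moreover

$$\|F(N+1)^{1/2}v\|^2\le\|F^2v\|\,\|(N+1)v\|\le CK^{1/2}\|F^2v\|\,\|(N+1)^{1/2}v\| .$$

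Together with (15) and $F\ge1$, this gives

$$\|Av\|+\|A^*v\|\le CK^{-1/4}\big(\|F^2v\|+\|Dv\|\big).\tag{16}$$

By (8) and (10), $\|F^2E_1\|\le CK^{c\gamma^2}$. Here and below we require $c\gamma_n^2\le\frac18$. Then

$$\|AE_1\|+\|A^*E_1\|\le\kappa_K:=CK^{-1/8}.\tag{17}$$

*We can now control the gap.* Let $\mu=\dim\mathrm{Hom}(M_0,M_1)$, and let $g(s)$ be the smaller of $1$ and the $(\mu+1)$-st min–max value of $|D|$. It is positive, because $D$ is Fredholm with kernel of dimension $\mu$. It is continuous by the min–max principle, because $\|(D'-D)E_1\|\le C_K|\varepsilon|$ uniformly in $s$.

Let $\Pi$ be the projection onto $(\ker Q')^\perp$. This space lies in $\ker Q'^*$ and is orthogonal to $\ker D'$. Hence, for $v_1$ in the domain of $Q'$ and $v_2$ in that of $Q'^*$,

$$g'\|\Pi v_1\|\le\|Q'v_1\|,\qquad g'\,|\langle v_2,Q'v_1\rangle|\le\|Q'^*v_2\|\,\|Q'v_1\| .\tag{18}$$

If $g<1$, there are unit vectors $u_1,u_2$ in the range of $E_1$ with $Qu_1=gu_2$ and $Q^*u_2=gu_1$. Take $v_1=(1-\varepsilon A)u_1$ and $v_2=(1+\varepsilon A^*)u_2$. By (14) and (17),

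$$\langle v_2,Q'v_1\rangle=g+O(\varepsilon^2),\qquad\|Q'^*v_2\|\,\|Q'v_1\|\le g^2(1+\kappa_K|\varepsilon|)+O(\varepsilon^2).$$

So $g'\le g(1+\kappa_K|\varepsilon|)+O(\varepsilon^2)$ for both signs of $\varepsilon$. If $g=1$ this is trivial. Since $g$ is continuous, we conclude that

$$|\log g(1)-\log g(0)|\le\kappa_K .\tag{19}$$

The sharp cutoffs at $2^m$ and $2^{m+1}$ both lie in $X_{2^m}$, and every $X_K$ contains a sharp cutoff at a power of two. Since $\sum_m\kappa_{2^m}<\infty$, all the gaps are bounded below by a single $g_*>0$.

*The ground states themselves also move very little.* Let $u\in\ker D$ and $u'\in\ker D'$ correspond to the same morphism. Solve $\dot U=-AU$ pointwise, with $U=1$ at $s$. At $s+\varepsilon$ we have $Q'U=UQ$ by (13). We also have $\mathrm{res}\circ U=\mathrm{res}$, because every term of $A$ contains a $\rho$. Therefore $u'=P'T'Uu$.

Put $v=(1-\varepsilon A)u$, so that $\|Q'v\|=O(\varepsilon^2)$. Since $T'$ has compact support, $T'Uu=T'v+O(\varepsilon^2)$. By (11), $P'T'v=P'v-P'h'Q'v$. Thus $u'=P'v+O(\varepsilon^2)$.

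By (18), $\Pi v=O(\varepsilon^2)$, so $\|\Pi u\|\le|\varepsilon|\,\|Au\|+O(\varepsilon^2)$. The same argument with $Q'^*$ and $(1+\varepsilon A^*)u$ bounds the projection of $u$ onto $(\ker Q'^*)^\perp$ by $|\varepsilon|\,\|A^*u\|+O(\varepsilon^2)$. These two projections add up to $1-P'$. Hence $\|u'-u\|\le2\kappa_K|\varepsilon|\,\|u\|+O(\varepsilon^2)$. Integrating along the segment gives

$$\|u(1)-u(0)\|\le(e^{2\kappa_K}-1)\|u(0)\|,\qquad\|u(1)\|\ge e^{-2\kappa_K}\|u(0)\| .\tag{20}$$

Summing over powers of two, we find that $\iota_\chi$ converges to an injective map $\iota$, with error $O(K^{-1/8})$.

*It remains to construct the operator on the whole Fock space.* Let $u$ be smooth and compactly supported in $z$ and in finitely many modes, and let it be the vacuum in all other modes. Such vectors are dense. Take $K$ so large that the excited modes have $k\le K$.

Let $v$ be one of $u,Qu,Q^*u$. The free supercharges annihilate the vacua. So $|v|$ is bounded by $C_uF$ times the vacuum Gaussians, and it has fixed compact support in the remaining variables. In $\Omega_k$ the mean of $e^{\mathrm{Re}\,p\cdot\phi_k}$ is $e^{|p|^2/8\omega_k}$. Hence, for every $\xi$ as in (8),

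$$\|e^{4\gamma|z|+2\mathrm{Re}\,\xi}v\|\le C_{u,\lambda}K^{c(\lambda^2+\gamma^2)} .\tag{21}$$

We claim that for $t>0$ and $l=0,1$,

$$\|e^{2\gamma|z|+\mathrm{Re}\,\xi}D^le^{-tD^2}v\|\le C_{u,\lambda}\,t^{-l/2}e^{t/2}K^{c(\lambda^2+\gamma^2)} .\tag{22}$$

Let $j_0\ge0$ be least with $2^{j_0}\ge1/t$. Split the exponent as $G_1+G_2$, where $G_2$ consists of the modes $k\ge2^{j_0}$. We use

$$\|e^{G_1+G_2}w\|^2\le\|e^{2G_1}w\|\,\|e^{2G_2}w\| .$$

For the slow part, $\mathrm{Lip}\,G_1\le2\gamma+\lambda\sqrt{2/t}$. Fourier inversion and (7) give

$$\|e^{2G_1}D^le^{-tD^2}e^{-2G_1}\|\le C_\lambda t^{-l/2}e^{c\gamma^2t},$$

and (21) bounds $e^{2G_1}v$.

For the fast part, divide the spectrum of $|D|$ into intervals of length $t^{-1/2}$. Since $2^{-j_0/2}\le\min(1,\sqrt t)$, estimate (8) gives

$$\|e^{2G_2}D^le^{-tD^2}\|\le C_\lambda t^{-l/2}K^{c\lambda^2}\sum_{m\ge1}m\,e^{c\lambda m-(m-1)^2}.$$

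This proves (22).

For $L\ge1$ write

$$R_\pm=(D\mp iL)^{-1}=\int_0^\infty(D\pm iL)\,e^{-t(D^2+L^2)}\,dt .$$

Then (22) yields

$$\|F^2R_\pm v\|\le C_uL^{-1}K^{c\gamma^2}.\tag{23}$$

With larger $\lambda$ it also bounds $F_KR_\pm v$, uniformly in $s$. From $QD=DQ^*$ we get

$$QR_+=\tfrac12(R_+-R_-)Q+\tfrac12(R_++R_-)Q^*,$$

and there are similar formulas for $Q^*$ and for $R_-$. So these weighted bounds also hold for $QRu$ and $Q^*Ru$, where $R=R_\pm$. We may therefore insert (14) in the resolvent identity:

$$(R'-R)u=-\varepsilon R'\big(Q'A-Q'^*A^*-AQ+A^*Q^*\big)Ru+O(\varepsilon^2).$$

The operators $R'Q'$ and $R'Q'^*$ are contractions, and $\|R'\|\le1/L$. Further, $\|DRu\|\le\|Du\|/L$, while $DQRu$ and $DQ^*Ru$ have norm at most $2\|Du\|$. By (16), (21) and (23), each of the four terms is at most $C_u|\varepsilon|L^{-1}K^{-1/8}$. The remainder is uniform in $s$. Summing over finer and finer partitions of the segment, we obtain

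$$\big\|(D_{\chi(1)}\mp iL)^{-1}u-(D_{\chi(0)}\mp iL)^{-1}u\big\|\le C_uL^{-1}K^{-1/8}.\tag{24}$$

Summation over powers of two shows that the resolvents have strong limits $R^\infty_\pm(L)$, independent of the choice of cutoffs. These satisfy the resolvent identity, so their range is independent of $L$. The range is dense, since

$$\|u+iLR_+^\infty(L)u\|\le C_uK^{-1/8}+\|D_\chi u\|/L,$$

and we may let first $L$ and then $K$ tend to infinity. The Trotter–Kato theorem [14] now gives (A); see also [15].

A common gap survives a strong resolvent limit, which gives (B). The projections $P_\chi$ are then one fixed continuous function of $D_\chi$, so they converge strongly to the projection onto $H_F$. Hence $\dim H_F\le\mu$, and $H_F$ contains the image of the injection $\iota$. This gives (C), and shows that $P_\chi$ converges in norm.

Finally, $\alpha(\phi(1))$ commutes with $Q$ in the graded sense. It maps $\ker D_\chi$ into $L^2$ by (8) and (10), and it restricts to $\alpha(z)$. Thus $P_\chi\alpha(\phi(1))\iota_\chi f=\iota_\chi(\alpha f)$, and (D) follows from (C). This completes the proof.

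Let us now return to quantum cohomology. Let $X$ be a toric Fano manifold of complex dimension $n$, with primitive ray generators $v$ and toric divisors $Z_v$. Choose $q_v\in\mathbb C^*$ and put $W=\sum q_vy^v$. Let $QH^*(X)$ be the small quantum cohomology in which a curve class $d$ has weight $\prod q_v^{Z_v\cdot d}$. The theorem of Batyrev and Givental [16] states that

$$QH^*(X)\cong\mathrm{Jac}(W)=\mathbb C[y^{\pm1}]/(\partial W/\partial y_j),\qquad Z_v\mapsto q_vy^v .\tag{25}$$

We need the standard Koszul factorizations [17]. Suppose that a superpotential equals $\sum t_jw_j$, where the $t_j$ cut out a submanifold transversally. Then $d=\sum(t_j\theta_j^*+w_j\theta_j)$ is a factorization $M$ on the exterior algebra in the $\theta_j$. Project the values of an endomorphism to $\theta$-degree zero and restrict to $t=0$. The argument used for $\mathrm{res}$ identifies $\mathrm{Hom}(M,M)$ with the Koszul homology of the functions $w_j$ on $\{t=0\}$, compatibly with multiplication by functions.

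Apply this on $Y\times Y$ to

$$W(y)-W(y')=\sum_j(y_j-y_j')\,w_j(y,y'),$$

with Laurent polynomials $w_j$, and call the factorization $\Delta$. The exponents on each proper face of the Newton polytope are linearly independent. So this superpotential belongs to our second example, and the bound $|\nabla W|\ge\beta m/C$ holds for it with $C$ independent of the $q_v$. The theorem therefore applies for all $\beta\le\beta_0(X)$ and all $q_v$.

On the diagonal, $w_j=\partial W/\partial y_j$. These functions have a compact, hence finite, common zero set. Their Koszul homology is thus $\mathrm{Jac}(W)$, in even degree. For $M_0=M_1=\Delta$ we arrive at

$$QH^*(X)\cong\mathrm{Jac}(W)\cong\mathrm{Hom}(\Delta,\Delta)\cong H_F .\tag{26}$$

By (D), the boundary observable $q_ve^{\beta v\cdot\phi(1)}$ of the first factor, projected to the ground states, acts as quantum multiplication by $Z_v$. For $\mathbb{CP}^n$ there are exactly $n+1$ ground states, and the resulting operator $\sigma$ satisfies $\sigma^{n+1}=\prod_vq_v$.

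We may also take $q_v=1$, the superpotential $W-W(y^0)$ on $Y$, and $t_j=y_j-y_j^0$. If $y^0$ is not critical, there is no zero-energy state. If it is critical, there are exactly $2^n$, half of each parity. The index vanishes in both cases. These are the dimensions of the Lagrangian Floer cohomology of the monotone torus fibre of $X$ with holonomy $y^0$ [18]. The count $2^n$ was predicted by Hori in a quadratic approximation [8].

We do not treat small radius in the Laurent case, and holomorphic curves enter our argument only through the cited theorems [16, 18]. In conclusion, the three parts of the result have the following origins:

\*) The continuum Hamiltonian exists because the nonconstant modes are $Q$-exact, which gives the field bound (8).

\*) No new ground states appear in the limit because a change of cutoff is a conjugation whose generator is small at low energy, by (13) and (17).

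\*) The isomorphism $QH^*(X)\cong H_F$ is the case of the diagonal factorization, and the quantum product is the action of the boundary observables.

&nbsp;

Footnotes and references

[1] E. Witten, J. Diff. Geom. 17 (1982) 661. The idea of deforming a supercharge by conjugation also comes from this paper.

[2] F. Ghaboussi, *On Quantum Cohomology*, arXiv preprint, August 1996.

[3] A. Jaffe, A. Lesniewski, J. Weitsman, Commun. Math. Phys. 112 (1987) 75 and 114 (1988) 147; A. Jaffe, A. Lesniewski, ibid. 114 (1988) 553.

[4] S. Janowsky, J. Weitsman, Commun. Math. Phys. 143 (1991) 85.

[5] A. Jaffe, Commun. Math. Phys. 219 (2001) 89.

[6] S. Klimek, A. Lesniewski, Commun. Math. Phys. 136 (1991) 327; S. Li, H. Wen, arXiv:1903.02713; H. Fan, J. Wang, arXiv:2610.27517.

[7] A. Kapustin, Y. Li, hep-th/0210296; I. Brunner, M. Herbst, W. Lerche, B. Scheuner, hep-th/0305133; M. Herbst, K. Hori, D. Page, arXiv:0803.2045, Section 2.4. The boundary obstruction was found by N. Warner, Nucl. Phys. B450 (1995) 663.

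[8] K. Hori, hep-th/0012179, Section 6.2.

[9] M. Herbst, C. I. Lazaroiu, hep-th/0404184. The exactness of the nonconstant modes, our (5), underlies such localization arguments.

[10] E. M. Babalic, D. Doryn, C. I. Lazaroiu, M. Tavakol, arXiv:1610.09103 and arXiv:1610.09813.

[11] P. Chernoff, J. Funct. Anal. 12 (1973) 401. For the use of finite propagation to estimate functions of an operator see J. Cheeger, M. Gromov, M. Taylor, J. Diff. Geom. 17 (1982) 15.

[12] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, Chapters V and VII. Exactness of the holomorphic Koszul complexes on global sections follows from Cartan's theorem B.

[13] This is an elementary number operator estimate of the type introduced by Glimm and Jaffe. The weighted identities leading to (8) and (10) are in the spirit of S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations* (1982).

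[14] M. Reed, B. Simon, *Methods of Modern Mathematical Physics I*, Theorem VIII.22. If the resolvents of self-adjoint operators converge strongly at a point of each open half-plane, and one limit has dense range, then the operators converge in the strong resolvent sense to a self-adjoint operator. Theorems VIII.20 and VIII.24 give the convergence of continuous functions and the persistence of gaps.

[15] The same proof applies to $i(Q-Q^*)$. Its limit $\tilde D_\infty$ has the same square $H$ as $D_\infty$, and $D_\infty(H+1)^{-1}$ anticommutes with $\tilde D_\infty(H+1)^{-1}$, since these identities hold at every cutoff. So both supersymmetries survive.

[16] V. Batyrev, Astérisque 218 (1993) 9; A. Givental, *A mirror theorem for toric complete intersections*, Progr. Math. 160 (1998) 141; see also K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, arXiv:0802.1703. The field theory with this superpotential is the mirror model of K. Hori, C. Vafa, hep-th/0002222.

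[17] T. Dyckerhoff, Duke Math. J. 159 (2011) 223; I. Brunner, D. Roggenkamp, arXiv:0707.0922.

[18] C.-H. Cho, Y.-G. Oh, math/0308225; for non-unitary holonomy, C.-H. Cho, J. Geom. Phys. 58 (2008) 1465.
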